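\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathop{\mathbb E}}
\renewcommand{\Pr}{\mathop{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pmone}{\{-1,1\}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Sub}[2]{\textsf{Subspace}\ensuremath{(#1,#2)}}
\newcommand{\LC}{\textsf{Label Cover}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\tr}{\mathsf{Tr}}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\qp}{\ensuremath{\mathrm{NP}\subseteq\mathrm{DTIME}(N^{O(\log\log N)})}}

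\title{Optimal Algorithms and Hardness for Subspace Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \Sub{k}{p} we are given $m$ points in $\R^n$, and seek a $k$-dimensional linear subspace minimizing the $\ell_p$ norm of the vector of Euclidean distances to the points. We determine the best approximation ratio achievable in polynomial time for $2\le p\le\infty$, when $k$ is part of the input.

\medskip
We give a deterministic $(1+\eps)\gamma_p$-approximation \emph{for every $k$ and every real $p\ge2$}, where $\gamma_p$ is the $L_p$ norm of a standard Gaussian. This improves the ratio of about $\sqrt2\,\gamma_{2\lceil p/2\rceil}$ due to Deshpande, Tulsiani and Vishnoi, and matches the NP-hardness bound of Guruswami, Raghavendra, Saket and Wu. For $p=\infty$ the ratio is $(1+o(1))\sqrt{2\ln m}$.

\medskip
We then prove matching hardness for unbounded $p$. In particular, the width of $m$ points cannot be approximated within $(1-\eps)\sqrt{2\ln m}$ unless \qp, and is NP-hard to approximate within $(\log m)^{1/2-\eps}$. The previous bound was $(\log m)^{\delta}$ for some $\delta>0$, under quasi-polynomial reductions. As a consequence, quadratic programming over $\pmone^n$ is hard to approximate within $\Omega(\log n)$ under the first assumption, which is tight, and is NP-hard to approximate within $(\log n)^{1-\eps}$.
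\end{abstract}

\noindent\textbf{Keywords:} approximation algorithms, convex programming, radii of point sets, label cover

\section{Introduction}
Fitting a low-dimensional subspace to a cloud of points is a basic way of summarizing high-dimensional data. The best fit depends on how heavily a single distant point is penalized. In the following problem the penalty ranges from least squares to the worst case.

\medskip
\noindent\underline{\Sub{k}{p}}: The input is a list of points $a_1,\dots,a_m\in\R^n$ and an integer $0\le k<n$. The goal is to
\[
\underset{V\,:\,\dim V=k}{\text{minimize}}\quad \Big(\sum_{i=1}^m d(a_i,V)^p\Big)^{1/p}
\]
over linear subspaces $V$, where $d$ is the Euclidean distance. For $p=\infty$ the objective is $\max_i d(a_i,V)$.

\medskip
Let $\gamma_p=(\E|g|^p)^{1/p}$ for $g\sim N(0,1)$. What is known depends on the range of $p$.

\begin{enumerate}
\item \textbf{Least squares ($p=2$).} The singular value decomposition solves the problem exactly.

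\item \textbf{Finite $p>2$.}
\begin{enumerate}
\item \emph{For constant $k$:} Sampling gives $(1+\eps)$-approximations \cite{SV,DV}.
\item \emph{For arbitrary $k$:} Deshpande, Tulsiani and Vishnoi \cite{DTV} rounded a convex relaxation with ratio $\gamma_{2\lceil p/2\rceil}\sqrt{2-1/(n-k)}$. They showed that the relaxation has gap at least $(1-\eps)\gamma_p$, and that this factor is Unique-Games hard. Guruswami, Raghavendra, Saket and Wu \cite{GRSW} proved that $(1-\eps)\gamma_p$ is NP-hard for each fixed $p\in(2,\infty)$. These upper and lower bounds meet only when $k=n-1$ and $p$ is an even integer.
\end{enumerate}

\item \textbf{Outer radii and width ($p=\infty$).} The optimum for $k=n-1$ is half the width of the point set $\{\pm a_i\}$.
\begin{enumerate}
\item \emph{Algorithms:} For $k=n-1$, the work of Nemirovski, Roos and Terlaky \cite{NRT} gives ratio $(1+o(1))\sqrt{2\ln m}$. Varadarajan, Venkatesh, Ye and Zhang \cite{VVYZ} obtained $O(\sqrt{\log m})$ for all $k$.
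\item \emph{Hardness:} Every constant factor is NP-hard for the width \cite{Bri}. For some $\delta>0$, a factor $(\log m)^\delta$ is impossible unless NP has quasi-polynomial time algorithms \cite{VVYZ}.
\end{enumerate}

\item \textbf{The range $p<2$.} We do not study this range, which behaves differently. Bhattiprolu \cite{Bha} recently proved almost polynomial hardness, under randomized quasi-polynomial reductions, for $\ell_1\to\ell_2$ subspace distortion, a form of \Sub{n-1}{1}.
\end{enumerate}

\subsubsection*{Our work}
We close the gaps in items 2(b) and 3. For $2\le p\le\infty$, the threshold turns out to be
\begin{equation}\label{eq:threshold}
\gamma_{p,m}:=\gamma_q\cdot m^{1/q-1/p},\qquad\text{where } q=\min\{p,\,2\ln m\}.
\end{equation}
Thus $\gamma_{p,m}=\gamma_p$ for $p\le2\ln m$, while $\gamma_{\infty,m}=(1+o(1))\sqrt{2\ln m}$.

On the algorithmic side, we give a deterministic $(1+\eps)\gamma_p$-approximation for all $k$ and all real $p\ge2$, and a $(1+\eps+o(1))\gamma_{p,m}$-approximation for all $k$ and $2\le p\le\infty$ (Theorem~\ref{thm:algo}). The relaxation is that of \cite{DTV}; the rounding is different. By \cite{GRSW}, the ratio is optimal for every fixed finite $p$ unless $\mathrm P=\mathrm{NP}$.

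On the hardness side, we treat $p=\infty$ and every efficiently computable $p=p(m)\to\infty$. We show that ratio $(1-\eps)\gamma_{p,m}$ is impossible in polynomial time unless \qp{} (Corollary~\ref{cor:hard}). This is the assumption in Feige's $\ln n$ threshold for set cover \cite{Feige}. For $p=\infty$ we also prove that ratio $(\log m)^{1/2-\eps}$ is NP-hard (Theorem~\ref{thm:np}). We do not obtain the sharp threshold for unbounded $p$ from $\mathrm P\ne\mathrm{NP}$ alone, and leave this open.

Our reductions are deterministic and produce instances with $k=n-1$. As observed in \cite{DTV}, appending zero coordinates transfers such results to $k=\lfloor n^\theta\rfloor$ for any fixed $\theta\in(0,1)$.

\subsubsection*{Other related problems}
\paragraph{Quadratic programming.} The problem \textsf{MaxQP} asks for the maximum over $\pmone^n$ of a quadratic form with zero diagonal. It has an $O(\log n)$-approximation \cite{NRT,Meg,CW}. Under quasi-polynomial reductions, it was shown hard to approximate within $(\log n)^\delta$ by Arora et al.\ \cite{ABHKS}, within $(\log n)^{1/6-o(1)}$ by Khot and Safra \cite{KSafra}, and within $(\log n)^{1-o(1)}$ by Minzer and Zheng \cite{MZ}. Our results for the width give the tight bound $\Omega(\log n)$ unless \qp, and NP-hardness within $(\log n)^{1-\eps}$ (Corollary~\ref{cor:qp}).

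\section{Preliminaries and Notation}
Norms of vectors use the counting measure, and $\norm\cdot$ means $\norm\cdot_2$. We assume $m\ge3$, and write $N$ for the size of the formula in a reduction from \textsf{3SAT}.

\subsection{The Subspace Approximation Problem}
Put $r=n-k$. We describe $V$ by a matrix $Z\in\R^{n\times r}$ whose columns are an orthonormal basis of $V^\perp$, so that $d(a,V)=\norm{Z^Ta}$. If $k=n-1$ and $A$ has rows $a_i^T$, the optimum is $\opt=\min_{\norm z=1}\norm{Az}_p$. The next claim lets a reduction restrict $z$ to a subspace.

\begin{claim}\label{clm:subspace}
Given a rational matrix $A$ with $n$ columns, a rational subspace $H\subseteq\R^n$, and rationals $\lambda_0>0$ and $\eps\in(0,1)$, we can compute in polynomial time a matrix $A'$ with $n$ more rows such that, for every $p$:
\begin{enumerate}
\item $\norm{A'z}_p=\norm{Az}_p$ for all $z\in H$;
\item if $\lambda\le\lambda_0$ and $\norm{Az}_p\ge\lambda\norm z$ on $H$, then $\norm{A'z}_p\ge(1-\eps)\lambda\norm z$ on $\R^n$.
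\end{enumerate}
\end{claim}
\begin{proof}
Let $\Pi$ be the orthogonal projection onto $H$. Stack $A\Pi$ on top of $(\lambda_0n/\eps)(I-\Pi)$. Item 1 is clear. If $\norm{z-\Pi z}\ge\eps\norm z$, some row of the second block has absolute value at least $\lambda_0\norm z$ at $z$. Otherwise $\norm{\Pi z}\ge(1-\eps)\norm z$, and the first block gives item 2.
\end{proof}

\subsection{Bernoulli and Gaussian Random Variables}
For even $q$ we have $\gamma_q^q=(q-1)!!\ge(q/e)^{q/2}$, and in general $\gamma_q=(1+o(1))\sqrt{q/e}$ as $q\to\infty$. With $q$ as in \eqref{eq:threshold}, it follows that
\begin{equation}\label{eq:asymp}
\gamma_{p,m}=(1+o(1))\,\sqrt q\,e^{-q/(2p)}\qquad(q\to\infty).
\end{equation}
We use the Khintchine inequality with its optimal constant.

\begin{theorem}[Haagerup \cite{Haa}]\label{thm:haa}
If $\xi\in\pmone^R$ is uniform, then $\E|\ip c\xi|^q\le\gamma_q^q\norm c^q$ for all $c\in\R^R$ and all real $q\ge2$.
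\end{theorem}

We also use two standard constructions with limited independence. First, if $\zeta_1,\zeta_2$ are independent uniform elements of a finite field $\F$, the elements $\zeta_1+l\zeta_2$, for $l\in\F$, are uniform and pairwise independent. Second, for $R,\kappa\ge2$ there is an explicit multiset $\Y_\kappa\subseteq\pmone^R$ whose random element has uniform, $\kappa$-wise independent coordinates. To get it, identify $[R]$ with a subset of $\F_{2^j}$, where $R\le2^j<2R$, and take the vector $((-1)^{\tr f(i)})_{i\in[R]}$ for each polynomial $f$ of degree less than $\kappa$. The size of $\Y_\kappa$ is a power of two between $2^\kappa$ and $(2R)^\kappa$. It is invariant under negation and contains the all-ones vector.

\section{Technical Overview}
\subsection{Algorithm for \Sub{k}{p}}
The relaxation returns a matrix $0\preceq X\preceq I$ of trace $r$, which must be turned into a projection of rank $r$. In \cite{DTV} the eigenvectors of $X$ are packed into $r$ bins, and each bin yields one signed combination. The factor $\sqrt2$ is the cost of uneven bins. In Section~\ref{sec:algo} we let an eigenvector contribute to several output vectors. By the Schur--Horn theorem, some projection of rank $r$ has the same diagonal as $X$ in the eigenbasis of $X$. Conjugating it by random signs gives a random projection with mean exactly $X$, to which Khintchine's inequality applies.

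\subsection{A short dictatorship test}
Following \cite{DTV,GRSW}, we encode a label $\alpha\in[R]$ by the basis vector $e_\alpha$, and test a vector $b$ with forms $\ip bx$, where $x\in\pmone^R$. A basis vector makes all these forms $\pm1$, while a flat unit vector makes them nearly Gaussian. To see a Gaussian value of size $t$, about $e^{t^2/2}$ vectors $x$ should be enough. Section~\ref{sec:test} constructs such a set explicitly.

\subsection{Hardness}
We next need a subspace that contains basis vectors in all blocks if a formula is satisfiable, and essentially only flat vectors if it is not. For constant $t$, such a subspace is obtained in \cite{GRSW} from smooth \LC{} \cite{Khot}. The size of that construction is exponential in the smoothness, which here would be a large power of $t$, whereas our budget is $e^{t^2/2}$.

In Section~\ref{sec:hard} we repeat a game $\ell=O(\log t)$ times, and project each coordinate only with a small constant probability $\beta$. Repetition of this kind appears in \cite{KSaket,KMS}, with $\beta$ small enough that certain distributions are statistically close. We instead compare exponents. The value of the game is $e^{-\Omega(\beta\ell)}$, and two inequalities that tensorize show that decoding loses only $e^{O(\beta^{3/2}\ell)}$.

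Section~\ref{sec:np} gives a different reduction, of polynomial size, from an arbitrary \LC{} instance. It needs no smoothness, and loses the square root of the logarithm of the alphabet size.

\section{Approximation Algorithm via Convex Programming}\label{sec:algo}
The relaxation of \cite{DTV} is
\begin{equation}\label{eq:relax}
\text{minimize}\quad\Big(\sum_{i=1}^m(a_i^TXa_i)^{p/2}\Big)^{1/p}
\qquad\text{subject to}\quad 0\preceq X\preceq I,\quad\tr(X)=r.
\end{equation}
Its value is at most $\opt$, because $X=ZZ^T$ is feasible. For $2\le p\le\infty$ the square of its objective is convex. We describe the algorithm in real arithmetic. All numerical steps can be done to polynomially many bits, and the errors absorbed into $\eps$: either the points span at most $k$ dimensions, which is a trivial case, or $\opt\ge2^{-\mathrm{poly}(\text{input size})}$.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.92\linewidth}
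\smallskip
\underline{\textsf{Input}}: a matrix $0\preceq X\preceq I$ with $\tr(X)=r$.
\begin{enumerate}
\item Write $X=\sum_{s=1}^n\lambda_sx_sx_s^T$ with $x_1,\dots,x_n$ orthonormal.
\item Find $v_1,\dots,v_n\in\R^r$ with $\norm{v_s}^2=\lambda_s$ and $\sum_sv_sv_s^T=I_r$.
\item Choose $\xi\in\pmone^n$ uniformly and output $Z=\sum_s\xi_s\,x_sv_s^T$.
\end{enumerate}
\smallskip
\end{minipage}}
\caption{The rounding algorithm}\label{fig:algo}
\end{figure}

The rounding is given in Figure~\ref{fig:algo}. For every choice of signs, $Z^TZ=\sum_sv_sv_s^T=I_r$, so the output is feasible. Step 2 is a case of the Schur--Horn theorem \cite{Horn}. We include the usual constructive proof by rotations (cf.\ \cite{CL}).

\begin{claim}
If $\lambda_1,\dots,\lambda_n\in[0,1]$ have integer sum $r$, the vectors in step 2 exist and can be found in polynomial time.
\end{claim}
\begin{proof}
We induct on the number of $\lambda_s$ outside $\{0,1\}$. If there are none, use the standard basis of $\R^r$ and zero vectors. Otherwise there are at least two, say $\lambda_1,\lambda_2$. Replace them by $\lambda_1'=\min\{1,\lambda_1+\lambda_2\}$ and $\lambda_2'=\lambda_1+\lambda_2-\lambda_1'$. One of these lies in $\{0,1\}$, so induction gives vectors $v_s'$ for the new list.

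We have $v_1'\perp v_2'$. Indeed, either $v_2'=0$, or $\norm{v_1'}=1$, in which case $\sum_s\ip{v_1'}{v_s'}^2=1$ forces orthogonality. Since $\lambda_2'\le\lambda_1\le\lambda_1'$, there is a $\theta$ with $\lambda_1=\lambda_1'\cos^2\theta+\lambda_2'\sin^2\theta$. Set $v_1=v_1'\cos\theta+v_2'\sin\theta$ and $v_2=-v_1'\sin\theta+v_2'\cos\theta$, and keep the other vectors. This gives the required lengths and preserves $\sum_sv_sv_s^T$.
\end{proof}

For $q\ge2$, let $\phi(y)=(\sum_jy_j^{2/q})^{q/2}$. As $2/q\le1$, this function is concave and nondecreasing on the nonnegative orthant.

\begin{lemma}\label{lem:moment}
For every $a\in\R^n$ and real $q\ge2$, we have $\E\norm{Z^Ta}^q\le\gamma_q^q\,(a^TXa)^{q/2}$.
\end{lemma}
\begin{proof}
The $j$th coordinate of $Z^Ta$ is $Y_j=\sum_sc_{js}\xi_s$, where $c_{js}=\ip a{x_s}v_s(j)$. Moreover $\sum_{j,s}c_{js}^2=\sum_s\lambda_s\ip a{x_s}^2=a^TXa$. By Jensen's inequality and Theorem~\ref{thm:haa},
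\[
\E\norm{Z^Ta}^q=\E\,\phi\big((|Y_j|^q)_j\big)\le\phi\big((\E|Y_j|^q)_j\big)\le\gamma_q^q\Big(\sum_{j,s}c_{js}^2\Big)^{q/2}.\qedhere
\]
\end{proof}

Summing over the points already gives expected ratio at most $\gamma_p$. Together with the gap instance of \cite{DTV}, this shows that the worst-case gap of \eqref{eq:relax} is exactly $\gamma_p$.

We now remove the randomness. Put $\sigma_i=(a_i^TXa_i)^{1/2}$ and $d_i=\norm{Z^Ta_i}/\sigma_i$. If $\sigma_i=0$ then $Z^Ta_i=0$ for all signs, and we put $d_i=0$.

\begin{lemma}\label{lem:derand}
Given $q\ge2$, $\eps\in(0,1)$ and a probability vector $\omega\in\R^m$, we can find signs with $(\sum_i\omega_id_i^q)^{1/q}\le(1+\eps)\gamma_q$, deterministically, in time polynomial in the input size, $q$ and $1/\eps$.
\end{lemma}
\begin{proof}
As above, $d_i^2=\sum_j(\sum_sc_{ijs}\xi_s)^2$ with $\sum_{j,s}c_{ijs}^2\le1$. Round each $c_{ijs}$ toward zero to a multiple of $\eta=\eps/n^2$. This changes each $d_i$ by at most $n^{3/2}\eta\le\eps$, for all signs. Let $Y_{ij}$ be the rounded sums. For a partial assignment $\tau$ of the signs, define
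\[
\Phi(\tau)=\sum_i\omega_i\,\phi\big((\E[\,|Y_{ij}|^q\mid\tau\,])_j\big).
\]
Initially $\Phi\le\gamma_q^q$, by Theorem~\ref{thm:haa}. By concavity, one of the two values of the next sign does not increase $\Phi$. We can evaluate $\Phi$ by dynamic programming, since all partial sums of $Y_{ij}$ lie in $\eta\mathbb Z\cap[-\sqrt n,\sqrt n]$. Once all signs are fixed, $\sum_i\omega_i(\sum_jY_{ij}^2)^{q/2}\le\gamma_q^q$. The triangle inequality now gives $(\sum_i\omega_id_i^q)^{1/q}\le\gamma_q+\eps\le(1+\eps)\gamma_q$.
\end{proof}

\begin{theorem}\label{thm:algo}
For every $k$ and $\eps\in(0,1)$, \Sub{k}{p} can be approximated deterministically
\begin{enumerate}
\item within $(1+\eps)\gamma_p$ for $2\le p<\infty$, in time polynomial in the input size, $p$ and $1/\eps$;
\item within $(1+\eps)\,2^{1/(2\ln m)}\,\gamma_{p,m}$ for $2\ln m<p\le\infty$, in time polynomial in the input size and $1/\eps$.
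\end{enumerate}
\end{theorem}
\begin{proof}
Let $X$ solve \eqref{eq:relax}, so that $\norm\sigma_p\le\opt$. We may assume $\sigma\ne0$. For finite $p$, put $w_i=\sigma_i^p/\norm\sigma_p^p$. The cost of $Z$ is then $\norm\sigma_p(\sum_iw_id_i^p)^{1/p}$. Item 1 is Lemma~\ref{lem:derand} with $q=p$ and $\omega=w$.

For item 2, take $q=2\ln m$ and $\omega_i=(w_i+1/m)/2$, with $w$ uniform if $p=\infty$. Writing $K=(1+\eps)\gamma_q$, we obtain
\[
\sum_iw_id_i^q\le2K^q\qquad\text{and}\qquad\max_id_i^q\le2mK^q.
\]
The second bound settles $p=\infty$. For finite $p$, the two bounds give
\[
\sum_iw_id_i^p\le2K^q\,(2mK^q)^{p/q-1}=\big(2^{1/q}K\,m^{1/q-1/p}\big)^p.\qedhere
\]
\end{proof}

\section{A Short Dictatorship Test}\label{sec:test}
Random sign vectors are known to behave as in the next lemma, up to constant factors \cite{LPRT}. We need an explicit set and the sharp constant. Splitting coordinates into buckets and reusing one seed across them are familiar from hitting sets for rectangles and halfspaces \cite{LLSZ,RS}.

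\begin{lemma}\label{lem:test}
Fix $\eps\in(0,1)$ and $D>0$. For all large enough integers $t$ and all $2\le R\le t^D$, we can construct in time $e^{O(t^2)}$ a multiset $\X\subseteq\pmone^R$ of size at most $e^{t^2/2}$ such that, for all $b\in\R^R$:
\begin{enumerate}
\item $\E_{x\in\X}\ip bx^2=\norm b^2$;
\item if $\norm b_\infty\le t^{-2}\norm b$, then $\max_{x\in\X}\ip bx\ge(1-\eps)\,t\,\norm b$.
\end{enumerate}
\end{lemma}

We begin with a lower bound on tails that uses only moments.

\begin{claim}\label{clm:tail}
Let $q$ be a large even integer and $h=2\lceil q^{2/3}\rceil$. Let $b$ be a unit vector with $\norm b_\infty\le1/(2q)$, and let $Y=\ip by$ for a random $y\in\Y_{2q}$. Then $\Pr[Y^2\ge q-2h]\ge\frac12e^{-q/2-h}$.
\end{claim}
\begin{proof}
The moments of $Y$ of order at most $2q$ are the same as for independent signs. All nonzero terms in the expansion of $\E Y^q$ are positive. Keeping those with $q/2$ distinct indices, each appearing twice, gives
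\[
\E Y^q\ge(q-1)!!\,\Big(1-\binom{q/2}2\norm b_4^4\Big)\ge\tfrac34\gamma_q^q.
\]
By Theorem~\ref{thm:haa} and the formula for even Gaussian moments,
\begin{align*}
\E\big[Y^q\,\mathbf 1_{Y^2<q-2h}\big]&\le(q-2h)^{h/2}\,\gamma_{q-h}^{q-h}\le\gamma_q^q\Big(\frac{q-2h}{q-h}\Big)^{h/2},\\
\E\big[Y^q\,\mathbf 1_{Y^2>q+2h}\big]&\le(q+2h)^{-h/2}\,\gamma_{q+h}^{q+h}\le\gamma_q^q\Big(\frac{q+h}{q+2h}\Big)^{h/2}.
\end{align*}
Both are $o(\gamma_q^q)$, since $h^2/q\to\infty$. So the event $|Y^2-q|\le2h$ contributes at least $\gamma_q^q/2$ to $\E Y^q$. Its probability is therefore at least $\frac12(q/e)^{q/2}(q+2h)^{-q/2}\ge\frac12e^{-q/2-h}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
Let $q=2t$, take $h$ as in Claim~\ref{clm:tail}, and set
\[
B=\lfloor(1-\eps)t/2\rfloor,\qquad\mu=\tfrac12e^{-q/2-h},\qquad L=\lceil2B/\mu\rceil=e^{t+o(t)}.
\]
Index $\Y_{2q}$ as $(y_\zeta)_{\zeta\in\F}$ by a field $\F$. Since $|\F|\ge16^t\ge L$, we can fix $\Lambda\subseteq\F$ of size $L$. Let $\X_0$ contain one vector for each choice of
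\begin{itemize}
\item a partition of $[R]$ into intervals $I_1,\dots,I_B$, and a pair $\zeta_1,\zeta_2\in\F$;
\item for each $j\le B$, an element $l_j\in\Lambda$ and a sign $s_j$.
\end{itemize}
This vector agrees on $I_j$ with $s_j\,y_{\zeta_1+l_j\zeta_2}$. Let $\X$ consist of all coordinatewise products of a member of $\X_0$ with a member of $\Y_2$. Then item 1 holds and $\X\supseteq\X_0$. Also
\[
|\X|\le(2R)^2\cdot R^B\cdot(2R)^{4q}\cdot(2L)^B=e^{Bt+o(t^2)}\le e^{t^2/2}.
\]

Now let $\norm b=1$ and $\norm b_\infty\le t^{-2}$. For each $j<B$, cut $[R]$ where the prefix sums of $b(i)^2$ first reach $j/B$. The restriction $b_j$ of $b$ to $I_j$ has $\norm{b_j}^2\ge1/B-t^{-4}$. Hence $\norm{b_j}_\infty/\norm{b_j}\le t^{-3/2}\le1/(2q)$.

Call $\zeta$ \emph{good for $j$} if $\ip{b_j}{y_\zeta}^2\ge(q-2h)\norm{b_j}^2$. By Claim~\ref{clm:tail}, at least a $\mu$ fraction of $\F$ is good for $j$. Choose $\zeta_1,\zeta_2$ at random. By Chebyshev's inequality, the probability that no $\zeta_1+l\zeta_2$ with $l\in\Lambda$ is good for $j$ is at most $1/(L\mu)\le1/(2B)$. So one pair $\zeta_1,\zeta_2$ works for all $j$. Choosing the $l_j$ and $s_j$ accordingly, we get $x\in\X_0$ with
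\[
\ip bx\ge B\sqrt{(q-2h)(1/B-t^{-4})}=(1-o(1))\sqrt{1-\eps}\;t\ge(1-\eps)t.\qedhere
\]
\end{proof}

\section{Optimal Hardness for Unbounded $p$}\label{sec:hard}
\subsection{Label Cover}
An instance $\G$ of \LC{} consists of a bipartite multigraph $(U,V,E)$, alphabets $\Sigma_U,\Sigma_V$, and a map $\pi_e:\Sigma_U\to\Sigma_V$ for each edge $e$. A labeling satisfies $e=(u,v)$ if $\pi_e$ sends the label of $u$ to that of $v$. The largest fraction of edges satisfied by a labeling is $\val(\G)$. In the repeated instance $\G^{\otimes j}$, vertices, edges and labels are $j$-tuples, and the maps act coordinatewise. We use the following form of Raz's parallel repetition theorem \cite{Raz}.

\begin{theorem}[Dinur and Steurer \cite{DS}]\label{thm:ds}
If $\val(\G)\le\delta\le1$, then $\val(\G^{\otimes j})\le\big(2\sqrt\delta/(1+\delta)\big)^{j/2}$.
\end{theorem}

In this section $\G$ is the clause--variable game given by the PCP theorem \cite{AS,ALMSS}. Here $U$ is a set of $N^{O(1)}$ clauses, each adjacent to its three variables. The alphabet $\Sigma=\Sigma_U=[7]$ indexes the satisfying assignments of a clause, and $\Sigma_V=\{0,1\}$. If the input formula is satisfiable, then $\val(\G)=1$. Otherwise $\val(\G)$ is bounded away from $1$, so $\val(\G^{\otimes j})\le\rho^j$ for all $j$ and an absolute constant $\rho<1$.

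For $\beta\in(0,1/2]$ and an integer $\ell$, define a weighted game $\G'$ as follows. Choose $u\in U^\ell$ uniformly. Independently for each $i$, let $w_i=u_i$ with probability $1-\beta$, and otherwise let $w_i$ be a random variable occurring in the clause $u_i$. The labels of $u$ form the set $\Sigma^\ell$. The map $\pi_{uw}$ acts coordinatewise, by the identity or by the map of $\G$.

Condition on the set $S$ of coordinates where $w_i$ is a variable, and on the clauses outside $S$. What remains is at least as hard to win as $\G^{\otimes|S|}$. Thus, for an unsatisfiable formula,
\begin{equation}\label{eq:val}
\val(\G')\le\E\rho^{|S|}\le e^{-(1-\rho)\beta\ell}.
\end{equation}

\subsection{Reduction from Label Cover}
Let $\beta$ and $c$ be the absolute constants of Lemma~\ref{lem:flat} below. Given $\eps$ and a large integer $t$, put $\ell=2\lceil(4\ln t)/c\rceil$ and $R=7^\ell=t^{O(1)}$. Take $\X\subseteq\pmone^{\Sigma^\ell}$ from Lemma~\ref{lem:test}.

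There is a vector of variables $b_u\in\R^{\Sigma^\ell}$ for each $u\in U^\ell$. We extend the maps $\pi$ to vectors by $\pi(b)(\sigma)=\sum_{\alpha:\pi(\alpha)=\sigma}b(\alpha)$. Let $H$ be the subspace defined by
\[
\pi_{uw}(b_u)=\pi_{u'w}(b_{u'})\qquad\text{whenever $u$ and $u'$ are both adjacent to $w$},
\]
and denote this common vector by $b_w$. The instance is
\begin{equation}\label{eq:instance}
\text{minimize}\quad\Big(\E_{u\in U^\ell}\ \E_{x\in\X}|\ip{b_u}x|^p\Big)^{1/p}
\qquad\text{subject to}\quad b\in H,\quad\E_u\norm{b_u}^2=1.
\end{equation}

\subsubsection*{Completeness}
\begin{claim}\label{clm:complete}
If the formula is satisfiable, \eqref{eq:instance} has value at most $1$ for every $p$.
\end{claim}
\begin{proof}
A labeling that satisfies $\G$ gives labels $\alpha_u$ that satisfy $\G'$. The vectors $b_u=e_{\alpha_u}$ are feasible, and $|\ip{b_u}x|=1$ for all $u$ and $x$.
\end{proof}

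\subsubsection*{Soundness}
The first claim says that projecting rarely creates large entries.

\begin{claim}\label{clm:four}
There is an absolute constant $C_0$ such that, for all $u\in U^\ell$ and $b\in\R^{\Sigma^\ell}$,
\[
\E_{w\mid u}\norm{\pi_{uw}(b)}_4^4\le e^{C_0\beta^2\ell}\,\norm b^4.
\]
\end{claim}
\begin{proof}
First let $\ell=1$ and $\norm b=1$. Define $s\in[0,1]$ by $\norm b_\infty^2=1-s^2$. Then $\norm b_4^4\le1-s^2$. For any map $\pi$, we have $\norm{\pi(b)}_4^4\le\norm b_1^4\le(1+3s)^4\le1+255s$. The expectation is therefore at most
\[
(1-\beta)(1-s^2)+\beta(1+255s)\le1-s^2/2+255\beta s\le1+C_0\beta^2,\qquad C_0=255^2/2.
\]

For general $\ell$, regard $b\mapsto(\pi_{uw}(b)(\sigma))_{w,\sigma}$ as a map from $\ell_2$ to $L_4$, where the pair $(w,\sigma)$ has measure $\Pr[w\mid u]$. It is the tensor product of the maps for the $\ell$ coordinates, and such norms are submultiplicative by a standard argument \cite{Beck}. Namely, let $T_i:\ell_2\to L_4(\mu_i)$ have norm $K_i$ for $i=1,2$, and split $b$ into slices $b^\alpha$ according to its first index. Then
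\[
\norm{(T_1\otimes T_2)b}_{L_4}^4\le K_1^4\int\Big(\sum_\alpha(T_2b^\alpha)^2\Big)^2d\mu_2
\le K_1^4\Big(\sum_\alpha\norm{T_2b^\alpha}_{L_4}^2\Big)^2\le K_1^4K_2^4\norm b^4,
\]
where the middle step is the triangle inequality in $L_2(\mu_2)$.
\end{proof}

The second claim says that projecting cannot cancel a large entry too well. Keeping only the event $w=u$ would lose a factor $e^{\Theta(\beta\ell)}$, which is too much compared with \eqref{eq:val}.

\begin{claim}\label{clm:survive}
For all $u\in U^\ell$, $\alpha\in\Sigma^\ell$ and $b\in\R^{\Sigma^\ell}$,
\[
b(\alpha)^2\le e^{4\beta^{3/2}\ell}\,\norm b\,\Big(\E_{w\mid u}\big[\pi_{uw}(b)(\pi_{uw}(\alpha))^2\big]\Big)^{1/2}.
\]
\end{claim}
\begin{proof}
Fix a coordinate $i$. Let $F\subseteq\Sigma$ be the random set of labels with the same image as $\alpha_i$ under the $i$th map. Put $M_i=\E[\mathbf 1_F\mathbf 1_F^T]$ and $f=e_{\alpha_i}$. We always have $\alpha_i\in F$, and $F=\{\alpha_i\}$ with probability at least $1-\beta$. Hence
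\[
f^TM_if=1,\qquad\norm{M_if-f}^2\le6\beta^2,\qquad M_i\succeq(1-\beta)ff^T.
\]
The last fact implies that $f$ is in the range of $M_i$ and that $f^TM_i^{-1}f\le1/(1-\beta)\le1+2\beta$. Here and below, negative powers are taken on the range.

Let $\Lambda$ be a random eigenvalue of $M_i$, where each eigenspace is chosen with probability equal to the squared length of the projection of $f$ onto it. Then $\Lambda>0$, and
\[
\E\Lambda=1,\qquad\E(\Lambda-1)^2\le6\beta^2,\qquad\E\frac{(\Lambda-1)^2}{\Lambda}=\E\Lambda^{-1}-1\le2\beta.
\]
For $x>0$ we have
\[
\frac1x-1+\frac{x^2-1}2=\frac{(x-1)^2(x+2)}{2x}\le\frac{(x^2-1)^2}x.
\]
Substituting $x=\sqrt\Lambda$, taking expectations and using Cauchy--Schwarz gives
\[
f^TM_i^{-1/2}f=\E\Lambda^{-1/2}\le1+\E\frac{(\Lambda-1)^2}{\sqrt\Lambda}\le1+\sqrt{6\beta^2\cdot2\beta}\le1+4\beta^{3/2}.
\]

Now let $M=M_1\otimes\dots\otimes M_\ell$. The expectation in the claim equals $b^TMb$. The vector $e_\alpha$ lies in the range of $M$, and $e_\alpha^TM^{-1/2}e_\alpha\le e^{4\beta^{3/2}\ell}$. Applying Cauchy--Schwarz twice,
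\[
b(\alpha)^2=\ip{M^{-1/4}e_\alpha}{M^{1/4}b}^2\le e^{4\beta^{3/2}\ell}\;b^TM^{1/2}b\le e^{4\beta^{3/2}\ell}\,\norm b\,(b^TMb)^{1/2}.\qedhere
\]
\end{proof}

Together, the two claims show that vectors in $H$ are flat on average.

\begin{lemma}\label{lem:flat}
There are absolute constants $\beta\in(0,1/2]$ and $c>0$ such that, if the formula is unsatisfiable, then for all $\ell$ and all $b\in H$,
\[
\E_u\norm{b_u}_\infty^2\le e^{-c\ell}\Big(\E_u\norm{b_u}^4\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $\alpha_u$ index an entry of $b_u$ of largest absolute value. Put $P_w(\sigma)=\Pr_{u\mid w}[\pi_{uw}(\alpha_u)=\sigma]$. Label each $u$ by $\alpha_u$ and each $w$ by a maximizer of $P_w$. This shows that
\[
\E_w\norm{P_w}^2\le\E_w\norm{P_w}_\infty\le\val(\G').
\]
Write $W=\E_u\norm{b_u}^4$. Since $b_w=\pi_{uw}(b_u)$ for every neighbor $u$ of $w$, Claim~\ref{clm:four} gives $\E_w\norm{b_w}_4^4\le e^{C_0\beta^2\ell}W$. By Cauchy--Schwarz,
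\[
\E_{u,w}\big[b_w(\pi_{uw}(\alpha_u))^2\big]=\E_w\sum_\sigma P_w(\sigma)\,b_w(\sigma)^2\le\big(\val(\G')\,e^{C_0\beta^2\ell}\,W\big)^{1/2}.
\]
Apply Claim~\ref{clm:survive} to each pair $(b_u,\alpha_u)$, average over $u$, and use Cauchy--Schwarz again. By $\E_u\norm{b_u}^2\le W^{1/2}$ and \eqref{eq:val}, we get
\begin{align*}
\E_u\norm{b_u}_\infty^2&\le e^{4\beta^{3/2}\ell}\cdot W^{1/4}\cdot\big(\val(\G')\,e^{C_0\beta^2\ell}\,W\big)^{1/4}\\
&\le\exp\Big(\ell\Big(4\beta^{3/2}+\frac{C_0\beta^2}4-\frac{(1-\rho)\beta}4\Big)\Big)\,W^{1/2}.
\end{align*}
The coefficient of $\ell$ is negative when $\beta$ is a small enough constant.
\end{proof}

\begin{lemma}\label{lem:sound}
If the formula is unsatisfiable and $t$ is large enough, then for every $4\le p\le\infty$ the value of \eqref{eq:instance} is at least $(1-\eps)^2\,t\,e^{-t^2/(2p)}$.
\end{lemma}
\begin{proof}
Take a feasible $b$ with objective value $\lambda$. We may assume $\lambda\le t$. Put $\lambda_u=(\E_x|\ip{b_u}x|^p)^{1/p}$. Item 1 of Lemma~\ref{lem:test} gives $\norm{b_u}\le\lambda_u$, so $\E_u\norm{b_u}^4\le\lambda^4\le t^4$. Since $e^{-c\ell}\le t^{-8}$, Lemma~\ref{lem:flat} gives $\E_u\norm{b_u}_\infty^2\le t^{-6}$.

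Call $u$ \emph{flat} if $\norm{b_u}_\infty\le t^{-2}\norm{b_u}$. The other vertices contribute at most $t^4\cdot t^{-6}\le\eps$ to $\E_u\norm{b_u}^2=1$. For a flat $u$, item 2 of Lemma~\ref{lem:test} gives
\[
\lambda_u\ge|\X|^{-1/p}(1-\eps)\,t\,\norm{b_u}\ge(1-\eps)\,t\,e^{-t^2/(2p)}\norm{b_u}.
\]
Therefore $\lambda^2\ge\E_u\lambda_u^2\ge(1-\eps)^3\,t^2e^{-t^2/p}$.
\end{proof}

To put \eqref{eq:instance} in standard form, let $z=|U|^{-\ell/2}b$, a vector of dimension $n=(7|U|)^\ell$. Each of the $m_0=|U|^\ell|\X|$ forms $\ip{b_u}x$ gives a row of $A$, and these rows are integral because $\ell$ is even. We remove the constraint $z\in H$ by Claim~\ref{clm:subspace}, with $\lambda_0=tm_0$. After renaming $\eps$, Claim~\ref{clm:complete} and Lemma~\ref{lem:sound} give the following.

\begin{theorem}\label{thm:hard}
For every $\eps\in(0,1)$ there are constants $C,t_0$ with the following property. Given a \textsf{3SAT} formula of size $N$ and an integer $t\ge t_0$, we can construct, deterministically in time $(N^{\log t}e^{t^2})^{O(1)}$, an integer $m_0$ and at most $N^{C\log t}e^{t^2/2}$ points such that, for all $4\le p\le\infty$, the optimum of \Sub{n-1}{p} satisfies
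\begin{align*}
\text{formula satisfiable}&\implies\opt\le m_0^{1/p},\\
\text{formula unsatisfiable}&\implies\opt\ge(1-\eps)\,t\,e^{-t^2/(2p)}\,m_0^{1/p}.
\end{align*}
\end{theorem}

\begin{corollary}\label{cor:hard}
Let $p=\infty$, or let $p=p(m)\to\infty$ be computable in time polynomial in $m$. Unless \qp, there is no $\eps>0$ for which \Sub{n-1}{p} on $m$ points has a polynomial time $(1-\eps)\gamma_{p,m}$-approximation. In particular, this rules out ratio $(1-\eps)\sqrt{2\ln m}$ for $p=\infty$.
\end{corollary}
\begin{proof}
Let $C$ be the constant of Theorem~\ref{thm:hard} for the error $\eta=\eps/2$. Fix an integer $K\ge C/\eta$, and set
\[
m=N^{K\lceil\log\log N\rceil},\qquad q=\min\{p(m),2\ln m\},\qquad t=\big\lfloor\sqrt{(1-\eta)q}\big\rfloor.
\]
For large $N$ we have $t\ge t_0$ and $\log t\le\log\log N$. The reduction runs in time $m^{O(1)}$ and outputs at most $N^{C\log\log N}m^{1-\eta}\le m$ points. Add zero points until there are exactly $m$. By \eqref{eq:asymp}, the ratio between the two cases is at least
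\[
(1-\eta)\,t\,e^{-q/(2p)}=(1-o(1))(1-\eta)^{3/2}\,\gamma_{p,m}>(1-\eps)\gamma_{p,m}.\qedhere
\]
\end{proof}

\section{NP-hardness for $p=\infty$}\label{sec:np}
We start from the following polynomial-size PCP.

\begin{theorem}[Moshkovitz and Raz \cite{MR}]\label{thm:mr}
There is a constant $c_1\ge1$ such that, for $\delta_0=\delta_0(N)\ge1/\log N$, \textsf{3SAT} reduces in polynomial time to distinguishing $\val(\G)=1$ from $\val(\G)\le\delta_0$, for \LC{} instances $\G$ whose alphabets have size $\exp(O(\delta_0^{-c_1}))$.
\end{theorem}

Fix $\eta\in(0,1/2)$, and put $B=\lfloor(\log N)^{1-\eta}\rfloor$ and $\delta=1/(64B^2)$. As in \cite{DS}, we combine Theorem~\ref{thm:mr} with a constant number of repetitions. Take $\delta_0=(\log N)^{-\eta/c_1}$ and an even constant $j\ge12c_1/\eta$. By Theorem~\ref{thm:ds}, the $j$-fold repetition has soundness $O((\log N)^{-3})$. So for large $N$ we obtain an instance $(U,V,E)$ of polynomial size whose value is either $1$ or at most $\delta$. Its alphabets have size at most $R$, where $\log R=O((\log N)^\eta)$, and $|E|$ is a perfect square. We assume that no vertex is isolated, and write $E(u)$ for the set of edges at $u$.

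To control the degrees, we sample edges. Let $L=R/\delta^2$. Let $\F$ be the smallest field of characteristic two with at least $\max\{L,|E|\}$ elements, and fix $\Lambda\subseteq\F$ of size $L$. For each $u$, fix a map $\psi_u:\F\to E(u)$ whose fibers have sizes as equal as possible. A \emph{sample at $u$} is a list $S=(\psi_u(\zeta_1+l\zeta_2))_{l\in\Lambda}$ with $\zeta_1,\zeta_2\in\F$. The entries of a random sample are pairwise independent. Each entry takes each value in $E(u)$ with probability between $1/(2|E(u)|)$ and $2/|E(u)|$.

The variables are vectors $b_v\in\R^{\Sigma_V}$ for $v\in V$, normalized by $\E_{(u,v)\in E}\norm{b_v}^2=1$. Let $\Y=\Y_4\subseteq\pmone^{\Sigma_V}$ and $T=\lceil2\sqrt{2B\ln(4R)}\,\rceil$. We minimize the largest absolute value of the following linear forms.
\begin{enumerate}
\item[(i)] The form $\ip y{b_v}$, for each $v\in V$ and $y\in\Y$.
\item[(ii)] The form $\frac1T\sum_{i=1}^B\ip{y_i}{b_{v_i}}$, for each $u\in U$, each sample $S$ at $u$, and all edges $e_i=(u,v_i)$ in $S$ and vectors $y_i\in\Y$ (repetitions allowed) such that
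\begin{equation}\label{eq:admissible}
\Big|\sum_{i=1}^By_i(\pi_{e_i}(\alpha))\Big|\le T\qquad\text{for every }\alpha\in\Sigma_U.
\end{equation}
\end{enumerate}
There are at most $|U|\,|\F|^2(L|\Y|)^B$ candidates for (ii). This is $N^{O(1)}$, since $B\log(L|\Y|)=O(\log N)$. Condition \eqref{eq:admissible} can be checked in polynomial time.

\subsubsection*{Completeness}
Given a labeling that satisfies every edge, let $b_v$ be the basis vector of the label of $v$. Forms of type (i) equal $\pm1$. Forms of type (ii) have absolute value at most $1$, by \eqref{eq:admissible} applied to the label of $u$.

\subsubsection*{Soundness}
\begin{lemma}
If the \LC{} instance has value at most $\delta$, then for every normalized $b$ some form has absolute value at least $B/(4T)$.
\end{lemma}
\begin{proof}
Since $T\ge\sqrt B$ and $\E_{y\in\Y}\ip y{b_v}^2=\norm{b_v}^2$, a form of type (i) suffices unless $\norm{b_v}^2\le B$ for all $v$. Assume that this bound holds. Call $v$, and the edges at $v$, \emph{long} if $\norm{b_v}\ge1/2$. By the normalization, at least a $3/(4B)$ fraction of the edges are long.

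For a long $v$, let $\Y^v=\{y\in\Y:\ip y{b_v}\ge\norm{b_v}/2\}$. We have $\E\ip y{b_v}^4\le3\norm{b_v}^4$. By the Paley--Zygmund inequality and symmetry, $\Y^v$ has density at least $3/32$ in $\Y$. Let $\mu_v\in[-1,1]^{\Sigma_V}$ be the mean of $\Y^v$, and put $\mu_v=0$ if $v$ is not long. The coordinate functions are orthonormal on $\Y$, so Bessel's inequality gives $\norm{\mu_v}^2\le32/3<11$.

For $e=(u,v)$, put $f_\alpha(e)=\mu_v(\pi_e(\alpha))^2\in[0,1]$. We can label each $v$ at random so that $\sigma$ is chosen with probability at least $\mu_v(\sigma)^2/11$. Hence, with $u$ drawn proportionally to its degree,
\[
\E_u\ \max_\alpha\ \E_{e\in E(u)}f_\alpha(e)\le11\delta.
\]
Let $S$ be a random sample at $u$. Given $u$, the average of $f_\alpha$ over $S$ has variance at most $1/L$. The largest of these at most $R$ deviations from the mean thus has expectation at most $\sqrt{R/L}=\delta$. Writing $\theta(S)$ for the fraction of long edges in $S$, we get
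\[
\E_{u,S}\ \max_\alpha\ \E_{e\in S}f_\alpha(e)\le23\delta<\frac3{8B^2}\le\frac1B\,\E_{u,S}\theta(S).
\]
So we can fix $u$ and $S$ with $\max_\alpha\E_{e\in S}f_\alpha(e)<\theta(S)/B$. This sample contains long edges, and the average of each $f_\alpha$ over them is at most $1/B$.

Independently for $i=1,\dots,B$, choose a random long edge $e_i=(u,v_i)$ from $S$ and a random $y_i\in\Y^{v_i}$. For each $\alpha$, the signs $y_i(\pi_{e_i}(\alpha))$ are independent. By Cauchy--Schwarz, their means have absolute value at most $1/\sqrt B$. Hoeffding's inequality shows that their sum exceeds $\sqrt B+\sqrt{2B\ln(4R)}\le T$ in absolute value with probability at most $1/(2R)$. Some outcome therefore satisfies \eqref{eq:admissible}. It defines a form of type (ii), whose value is at least $B/(4T)$ because each $\ip{y_i}{b_{v_i}}\ge1/4$.
\end{proof}

For the standard form, let $z$ contain one copy of $b_v/\sqrt{|E|}$ for each edge at $v$. Require the copies to be equal, and apply Claim~\ref{clm:subspace}. We obtain $m=N^{O(1)}$ points with $\opt\le1$ in the satisfiable case, and $\opt=\Omega(\sqrt{B/\log R})=\Omega((\log N)^{1/2-\eta})$ otherwise. Choosing $\eta<\eps$ proves the following.

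\begin{theorem}\label{thm:np}
For every $\eps\in(0,1/2)$, it is NP-hard to distinguish instances of \Sub{n-1}{\infty} on $m$ points with $\opt\le1$ from those with $\opt\ge(\log m)^{1/2-\eps}$.
\end{theorem}

\appendix
\section{Hardness of Quadratic Programming}
\begin{corollary}\label{cor:qp}
There is a constant $c_2>0$ such that \textsf{MaxQP} on $n$ variables has no polynomial time $(c_2\log n)$-approximation unless \qp. For every $\eps\in(0,1)$, approximating it within $(\log n)^{1-\eps}$ is NP-hard.
\end{corollary}
\begin{proof}
Let $A$ be an instance of \Sub{n-1}{\infty} with $m$ rows, and suppose that either $\opt\le1$ or $\opt\ge g$, for an integer $g\ge2$. We reduce it to \textsf{MaxQP} with $2m^2g^2$ variables and gap $g^2/4$. The two statements then follow from the instances in Corollary~\ref{cor:hard}, with $g=\lfloor\sqrt{\ln m}\rfloor$, and in Theorem~\ref{thm:np}, with a smaller $\eps$.

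If $A^TA\not\succeq I$, then $\opt<1$ and we already know which case holds. Otherwise $A^+=(A^TA)^{-1}A^T$ has operator norm at most $1$. Consider the quadratic form
\[
Q(y)=\norm{A^+y}^2-2\norm{y-AA^+y}^2,\qquad y\in[-1,1]^m.
\]
If a unit vector $z$ has $\norm{Az}_\infty\le1$, then $Q(Az)=1$. Suppose instead that $\opt\ge g$. For $y\in[-1,1]^m$, put $z=A^+y$ and $d=\norm{y-Az}$. Then $g\norm z\le\norm{Az}_\infty\le1+d$, so
\[
Q(y)\le\frac{2(1+d^2)}{g^2}-2d^2\le\frac2{g^2}.
\]

It remains to remove the diagonal of $Q$, whose entries lie in $[-2,1]$. We use the averaging device of \cite{ABHKS}. Substitute $y_i=\frac1J\sum_{j=1}^Jx_{ij}$ with $J=2mg^2$, and delete the monomials $x_{ij}^2$. On $[-1,1]^{mJ}$ this changes the value by at most $2m/J=1/g^2$. The new form is multilinear, so its maximum over the cube is attained at a vertex. This maximum is at least $3/4$ in the first case and at most $3/g^2$ in the second.
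\end{proof}

\end{document}
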